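\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Nb}{\overline N}
\newcommand{\Aut}{\operatorname{Aut}}
\renewcommand{\labelenumi}{{\rm (\arabic{enumi})}}

\title{The dimension of the Hilbert scheme of space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the integral non-degenerate curves of degree $d\ge5$ and geometric genus $g$ in $\PP^3$ depend on exactly $\max\{4d,\,2d+g+8\}$ parameters, for every $g$ allowed by Castelnuovo's bound. We also prove that the Hilbert scheme of smooth space curves is reduced of pure dimension $4d$ for $g\le 2d-9$, and normal for $g\le 2d-10$. Tetragonal curves on ruled surfaces show that both ranges are optimal. As an application, the conjecture that Brill-Noether theory holds in low codimension is true in $\PP^3$.
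\end{abstract}
\maketitle

\section{Introduction}

The ground field is $\mathbb C$ throughout. Let $H(d,g)$ be the Hilbert scheme of smooth connected non-degenerate curves of degree $d$ and genus $g$ in $\PP^3$. Let $V(d,g)$ be the subset of the Chow variety formed by the integral non-degenerate curves of degree $d$ and geometric genus $g$. By Castelnuovo's bound, both are empty if $g>\pi(d):=\lfloor (d-2)^2/4\rfloor$.

Every component of $H(d,g)$ has dimension at least $4d$. A component can be larger: for $d\ge5$, the curves lying on quadrics depend on $2d+g+8$ parameters. It can also be generically non-reduced, as Mumford \cite{Mumford} discovered; see \cite{GP,Kleppe,Nasu} for further examples. Chen \cite{Chen} improved the lower bound in large genus. In the other direction, the best bound for all $(d,g)$ that we know of is $\dim H(d,g)\le 4d+g$ (\cite[\S2.b]{Harris}, cf.~\cite[\S2]{Chen}). Eisenbud and Harris \cite{EH92} computed the dimension of the Chow variety of curves, in which the genus is not fixed.

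Here we determine the dimension of $V(d,g)$ for each genus, and we find the range in which $H(d,g)$ has neither of the two pathologies.

\begin{thm}\label{thm:main1}
\begin{enumerate}
\item We have
\[
\dim V(d,g)\le\max\{4d,\ 2d+g+8\},
\]
with equality whenever $d\ge5$ and $0\le g\le\pi(d)$. In particular, this number bounds the dimension of every component of $H(d,g)$.
\item If $g\le 2d-9$, then $H(d,g)$ is a reduced local complete intersection of pure dimension $4d$.
\item If $g\le 2d-10$, then $H(d,g)$ is normal.
\end{enumerate}
\end{thm}

The ranges cannot be enlarged. For every $s\ge3$, Proposition~\ref{prop:tetragonal} shows that
\begin{itemize}
\item $H(6s-6,12s-21)$, where $g=2d-9$, is not normal;
\item $H(6s-5,12s-18)$, where $g=2d-8$, has a generically non-reduced component;
\item $H(6s-4,12s-15)$, where $g=2d-7$, has a component of dimension $4d+1$.
\end{itemize}
For $s=3$, the second item is the example of Gruson and Peskine \cite{GP} on a ruled cubic.

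Earlier results about all the components of $H(d,g)$ come from irreducibility theorems, due to Ein \cite{Ein} for $d\ge g+3$ and extended to $d\ge g$ (see \cite{KKL,KK}), or concern low degree \cite{Guffroy}. Theorem~\ref{thm:main1} also settles the case of $\PP^3$ of a conjecture of Eisenbud and Harris \cite[Conjecture~19.6]{EH24}. It predicts that a component whose image in $\mathcal M_g$ has codimension at most $g-5$ has the expected dimension (cf.~Corollary~\ref{cor:BN}). Keem \cite{Keem} recently disproved this conjecture in projective spaces of higher dimension.

We deduce Theorem~\ref{thm:main1} from the next result. For an integral curve in $\PP^3$ with normalization $\varphi:C\to\PP^3$, let $\Nb_\varphi$ be the normal sheaf of $\varphi$ modulo torsion. For a smooth curve this is the normal bundle $N_C$.

\begin{thm}\label{thm:main2}
Let $B$ be an irreducible subvariety of $V(d,g)$ whose general member satisfies $H^1(C,\Nb_\varphi)\ne0$. Suppose that
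\[
\dim B\ge\max\{4d-1,\ 2d+g+8\}.
\]
Then $\dim B=2d+g+8$. Moreover, the general member either
\begin{enumerate}
\item lies on a quadric, or
\item lies on a rational surface ruled by lines, and meets the general ruling in four points.
\end{enumerate}
\end{thm}

A nonzero obstruction space gives a quotient line bundle of $\Nb_\varphi$ with few sections. We show that the curves passing through enough general points then sweep out a surface, which does not depend on the points. This surface is uniruled, and we count the pairs consisting of a curve and a surface by adjunction theory. The relation between normal bundles and general points is that of Perrin \cite{Perrin}. Counting such pairs is the method of Kleppe \cite{Kleppe}. The principle that large families of curves come from subvarieties on which an adjoint divisor fails to be positive underlies the work of Lehmann and Tanimoto \cite{LT} on rational curves.

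In \S\ref{sect:prelim} we collect facts on families of maps and on uniruled surfaces. Theorem~\ref{thm:main2} is proved in \S\ref{sect:special}. Theorem~\ref{thm:main1} is proved in \S\ref{sect:dimension}, where we also construct the examples.

\section{Preliminaries}\label{sect:prelim}

\subsection{Families of maps}

Let $X$ be a smooth projective variety. A \emph{family of maps} to $X$ consists of a smooth projective morphism $\mathcal V\to B$ with connected fibers, where $B$ is smooth and irreducible, and a morphism $\mathcal V\to X$ whose restriction $\varphi_b:V_b\to X$ to each fiber is birational onto its image. We call the family \emph{effective} if $b\mapsto\varphi_b(V_b)$ has finite fibers.

An irreducible subvariety of the Chow variety that parametrizes integral curves or surfaces gives an effective family over a dense open subset. For curves we take the normalizations, and for surfaces the minimal resolutions of the normalizations. We shrink $B$ freely, and we may take its general point to be very general.

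For $\varphi:V\to X$ in such a family, let $N_\varphi$ be the cokernel of $T_V\to\varphi^*T_X$, and let $\Nb_\varphi$ be its quotient by torsion. There is a characteristic map $T_bB\to H^0(V,N_\varphi)$ (cf.~\cite[\S3.4]{Sernesi}). The following lemma is well known (cf.~\cite{AC}).

\begin{lem}\label{lem:char}
If the family is effective and $b$ is general, then the composition $T_bB\to H^0(V,N_\varphi)\to H^0(V,\Nb_\varphi)$ is injective.
\end{lem}

\begin{proof}
After shrinking $B$, the images $Z_b=\varphi_b(V_b)$ form a flat family. This gives a morphism with finite fibers from $B$ to the Hilbert scheme of $X$. By generic smoothness, its differential $T_bB\to\operatorname{Hom}(\mathcal I_{Z_b},\OO_{Z_b})$ is injective. Since $Z_b$ is integral, a nonzero homomorphism is nonzero at the generic point of $Z_b$. There it coincides with the characteristic section.
\end{proof}

If $V=C$ is a curve of genus $g$, then $\Nb_\varphi$ is locally free and
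\begin{equation}\label{eq:degree}
\deg\Nb_\varphi\le -K_X\cdot\varphi(C)+2g-2 .
\end{equation}
For a curve of degree $d$ in $X=\PP^3$, the bundle $\Nb_\varphi$ is globally generated of rank $2$, and $\chi(\Nb_\varphi)\le4d$.

A line bundle $A$ on $C$ is \emph{special} if $H^1(A)\neq0$. In that case $h^0(A)\le g$. If moreover $h^0(A)>0$, then $h^0(A)\le\frac12\deg A+1$ by Clifford's theorem.

\subsection{Uniruled surfaces in $\PP^3$}\label{subsec:surfaces}

Let $\Sigma_0\subset\PP^3$ be an integral surface of degree $s\ge2$, and let $f:\Sigma\to\Sigma_0$ be the minimal resolution of its normalization. We put $H=f^*\OO(1)$ and $K=K_\Sigma$. Then $H$ is nef and big, $H^2=s$, and $H$ is positive on every $(-1)$-curve. We call $\Sigma$ a \emph{scroll} if it is a $\PP^1$-bundle over a smooth curve and its fiber $F$ satisfies $H\cdot F=1$.

\begin{lem}\label{lem:adjunction}
If $K+H$ is not nef, then $\Sigma$ is a scroll or $(\Sigma,H)\simeq(\PP^2,\OO(2))$.
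\end{lem}

\begin{proof}
As $H$ is nef, the cone theorem gives a $K$-negative extremal ray on which $K+H$ is negative. This ray is not spanned by a $(-1)$-curve, since $H$ is positive on such a curve. Hence either $\Sigma$ is a $\PP^1$-bundle with $0<H\cdot F<2$, or $\Sigma=\PP^2$ and $H$ has degree $1$ or $2$. Degree $1$ is excluded by $s\ge2$.
\end{proof}

\begin{lem}\label{lem:moduli}
Suppose that $\Sigma_0$ is uniruled and is the general member of an irreducible $n$-dimensional family of surfaces in $\PP^3$.
\begin{enumerate}
\item We have $n\le4h^0(\Sigma,H)+9-2K^2$.
\item If $\Sigma$ is a scroll over a curve $Y$ of genus $\gamma$, then $n\le4s+2\gamma+1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $\gamma=h^1(\OO_\Sigma)$, so that $\chi(\OO_\Sigma)=1-\gamma$. On a free rational curve, $\Omega_\Sigma(K)$ is a sum of line bundles of negative degree. Hence $h^2(T_\Sigma)=h^0(\Omega_\Sigma(K))=0$, and Riemann-Roch gives
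\[
h^1(T_\Sigma)-h^0(T_\Sigma)=10(1-\gamma)-2K^2 .
\]
The Euler sequence gives $h^0(f^*T_{\PP^3})\le4h^0(H)-1+\gamma$. By Lemma~\ref{lem:char},
\[
n\le h^0(N_f)\le h^0(f^*T_{\PP^3})-h^0(T_\Sigma)+h^1(T_\Sigma)\le4h^0(H)+9-9\gamma-2K^2 .
\]

(2) The rulings define a map from $Y$ to the Grassmannian $G$ of lines in $\PP^3$. It is birational onto a curve of degree $s$, which determines $\Sigma_0$. After a generically finite base change, we obtain an effective $n$-dimensional family of such maps. Since $T_G$ is globally generated and $-K_G=\OO_G(4)$, the bundle $\Nb$ of $Y\to G$ is globally generated of rank $3$ and degree at most $4s+2\gamma-2$. Two general sections span a trivial subbundle with quotient $\det\Nb$. Therefore
\[
n\le h^0(\Nb)\le2+h^0(\det\Nb)\le\deg\Nb+3\le4s+2\gamma+1.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:hodge}
Let $A_1,A_2,\Gamma$ be nef divisors on $\Sigma$ with $\Gamma^2>0$. Then
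\[
(A_1\cdot A_2)\,\Gamma^2\le2(A_1\cdot\Gamma)(A_2\cdot\Gamma).
\]
\end{lem}

\begin{proof}
Write $A_i\equiv a_i\Gamma+R_i$ with $R_i\cdot\Gamma=0$. Then $a_i\ge0$, and $A_i^2\ge0$ gives $-R_i^2\le a_i^2\Gamma^2$. The intersection form is negative definite on $\Gamma^\perp$, so $R_1\cdot R_2\le a_1a_2\Gamma^2$ by the Cauchy-Schwarz inequality. Thus $A_1\cdot A_2\le2a_1a_2\Gamma^2$.
\end{proof}

\section{Families of curves with special normal bundle}\label{sect:special}

This section contains the proof of Theorem~\ref{thm:main2}. Let $\mathcal C\to B$ be an effective family of maps from curves to $\PP^3$, and put $D=\dim B$. Let $\varphi:C\to\PP^3$ correspond to a general point $b\in B$. By Lemma~\ref{lem:char} we regard $T:=T_bB$ as a $D$-dimensional subspace of $H^0(C,\Nb_\varphi)$.

\begin{prop}\label{prop:sweep}
Suppose that $\Nb_\varphi$ has a quotient line bundle $Q$ with $D\ge2h^0(Q)+2$. Then there is a rational map $\sigma$ from $B$ to the space of integral surfaces in $\PP^3$ such that
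\begin{enumerate}
\item the image of $\sigma$ has dimension at most $h^0(Q)$, and
\item the curves in the component of $\sigma^{-1}(\sigma(b))$ through $b$ sweep out the surface $\sigma(b)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal C^k$ be the $k$-fold fiber product of $\mathcal C$ over $B$. It is smooth and irreducible of dimension $D+k$. Let $e_k:\mathcal C^k\to(\PP^3)^k$ be the evaluation map. At a general point $(b,P)$, where $P=(p_1,\dots,p_k)$, the kernel and the cokernel of $de_k$ are those of
\[
T\longrightarrow\bigoplus_{i=1}^k\Nb_\varphi\big|_{p_i}.
\]
We denote this kernel by $T(-P)$.

Let $\nu\ge0$ be the largest integer for which $e_\nu$ is dominant. For $k=\nu$ the map above is surjective, and hence so is $H^0(Q)\to\bigoplus_iQ|_{p_i}$. Therefore
\[
\nu\le h^0(Q)\qquad\text{and}\qquad D-2\nu\ge2 .
\]

Let $(b,P)\in\mathcal C^\nu$ be general. The fiber of $e_\nu$ through it is smooth there, of dimension $D-2\nu$ and with tangent space $T(-P)$. Let $\mathcal F(b,P)$ be the unique component of this fiber through $(b,P)$. Let $\Sigma(b,P)$ be the closure of the union of the corresponding curves. It is irreducible. Its dimension is at least $2$ because the family is effective, and it is not $\PP^3$ because $e_{\nu+1}$ is not dominant. So $\Sigma(b,P)$ is a surface.

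We claim that $\Sigma(b,P)$ does not depend on $P$. Take a general point $(b,p_1,\dots,p_{\nu+1})$ of $\mathcal C^{\nu+1}$, and let $\mathcal G$ be the component of the fiber of $e_{\nu+1}$ through it. As $e_{\nu+1}$ is not dominant,
\[
\dim\mathcal G\ge(D+\nu+1)-(3\nu+2)=D-2\nu-1\ge1 .
\]
Hence the curves of $\mathcal G$ sweep out a variety of dimension at least $2$. Let $P_i$ be obtained by omitting $p_i$. Forgetting $p_i$ maps $\mathcal G$ into $\mathcal F(b,P_i)$, so this variety equals $\Sigma(b,P_i)$ for every $i$. Thus $\Sigma(b,P)$ is unchanged when one point of $P$ is replaced by a general point, and the claim follows.

We put $\sigma(b)=\Sigma(b,P)$. By construction $\sigma$ is constant on the image of $\mathcal F(b,P)$ in $B$, which gives (2). It also shows that $T_1:=\ker d\sigma_b$ contains $T(-P)$ for general $P$. Hence the sections in $T_1$ that vanish on $P$ form the space $T(-P)$, of dimension $D-2\nu>0$. A general point imposes at least one condition on any nonzero space of sections. So $\dim T_1\ge(D-2\nu)+\nu=D-\nu$, and the image of $\sigma$ has dimension at most $\nu\le h^0(Q)$.
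\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
We keep the notation above. By assumption, $D\ge2d+g+8$ and $D\ge4d-1$.

\smallskip
\noindent\emph{Step 1: a quotient with few sections.}
By Serre duality there is a nonzero map $\Nb_\varphi\to K_C$. Its image $Q$ and its kernel $S$ are line bundles, and $\deg S+\deg Q\le4d+2g-2$ by \eqref{eq:degree}. The bundle $Q$ is special and globally generated. With $q=h^0(Q)$ we thus have
\[
q\le g,\qquad\deg Q\ge2q-2,\qquad D\le h^0(S)+q .
\]
In particular $h^0(S)>0$. If $S$ were special, then Clifford's theorem would give $D\le\frac12(\deg S+\deg Q)+2\le2d+g+1$, which is false. So $S$ is non-special, and
\[
D\le\deg S-g+1+q\le4d+g-1-\deg Q+q\le4d+g+1-q .
\]
It follows that $q\le2d-7$. Hence $2q+2\le g+2d-5<D$, and Proposition~\ref{prop:sweep} applies. We obtain a family of surfaces of dimension
\begin{equation}\label{eq:n}
n\le\min\{g,\ 2d-7\}.
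\end{equation}

\smallskip
\noindent\emph{Step 2: the curves on a fixed surface.}
Put $\Sigma_0=\sigma(b)$. This surface is not a plane, and we use the notation of \S\ref{subsec:surfaces} for it. The curves in the fiber of $\sigma$ sweep out $\Sigma_0$. So they lift to an effective family of maps $\psi:C\to\Sigma$ of dimension $D-n$. The curve $\Gamma=\psi(C)$ moves and is therefore nef, and $H\cdot\Gamma=d$. Put $\kappa=-K\cdot\Gamma$.

By Lemma~\ref{lem:char} and \eqref{eq:n}, the line bundle $\Nb_\psi$ has at least $D-n\ge g+15$ independent sections. Hence it is non-special. By \eqref{eq:degree} we get $D-n\le\kappa+g-1$, that is,
\begin{equation}\label{eq:D}
D\le\kappa+n+g-1 .
\end{equation}
Together with \eqref{eq:n} and $D\ge2d+g+8$, this gives
\begin{equation}\label{eq:kappa}
\kappa+n\ge2d+9,\qquad\kappa\ge16 .
\end{equation}
Since $\Gamma$ is nef and $K\cdot\Gamma<0$, all plurigenera of $\Sigma$ vanish, and $\Sigma$ is uniruled. Finally, adjunction together with \eqref{eq:D} and \eqref{eq:n} gives
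\begin{equation}\label{eq:square}
\Gamma^2\ge2g-2+\kappa\ge D-1+(g-n)\ge4d-2 .
\end{equation}

\smallskip
\noindent\emph{Step 3: $\Sigma$ is a scroll.}
Suppose first that $K+H$ is nef. Put
\[
u=(K+H)\cdot\Gamma=d-\kappa,\qquad w=(K+H)\cdot H .
\]
Then $u\ge0$, so $d\ge\kappa\ge16$. The Hodge index theorem, Lemma~\ref{lem:hodge} and \eqref{eq:square} give
\[
4s\le\frac{4d^2}{4d-2}<d+1,\qquad 2w\le\frac{4du}{4d-2}<u+1 .
\]
Thus $4s\le d$ and $2w\le u$.

A general hyperplane section is a smooth connected curve of genus $w/2+1$ on $\Sigma$, and $H$ has degree $s$ on it. We apply Riemann-Roch to this line bundle if it is non-special, and Clifford's theorem otherwise. This yields
\[
h^0(\Sigma,H)\le\max\{s+1-w/2,\ s/2+2\}.
\]
Moreover, $(K+H)^2\ge0$ means that $K^2\ge s-2w$. By Lemma~\ref{lem:moduli}(1),
\[
n\le\max\{2s+2w+13,\ 4w+17\}\le\max\{d/2+u+13,\ 2u+17\}.
\]
Adding $\kappa=d-u$ and using $d\ge\kappa\ge16$, we find
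\[
\kappa+n\le\max\{3d/2+13,\ 2d+17-\kappa\}\le2d+5 .
\]
This contradicts \eqref{eq:kappa}.

Suppose next that $(\Sigma,H)=(\PP^2,\OO(2))$. Then $d$ is even, $\kappa=3d/2$, and $n\le15$ by Lemma~\ref{lem:moduli}(1). The inequalities \eqref{eq:kappa} force $d=12$ and $n=15$. But then $\Gamma$ is a plane sextic, and $n\le g\le10$, a contradiction.

By Lemma~\ref{lem:adjunction}, $\Sigma$ is a scroll over a curve of some genus $\gamma$.

\smallskip
\noindent\emph{Step 4: curves on scrolls.}
Put $k=\Gamma\cdot F$ and $\ell=s+2\gamma-2$. We have $k\ge1$, since the curve is not a line. Numerically,
\[
K\equiv-2H+\ell F,\qquad\Gamma\equiv kH+(d-ks)F .
\]
Therefore $\kappa=2d-k\ell$, and adjunction gives
\begin{equation}\label{eq:genus}
2g-2\le\Gamma^2-\kappa=2(k-1)d-k^2s+k\ell .
\end{equation}
By \eqref{eq:kappa} and Lemma~\ref{lem:moduli}(2),
\begin{equation}\label{eq:scroll}
k\ell+9\le n\le4s+2\gamma+1=4\ell+9-6\gamma .
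\end{equation}

If $s=2$, then $\gamma=\ell=0$ and $\kappa+n=2d+9$. So $D=2d+g+8$ by \eqref{eq:D}, and we are in case (1).

Let $s\ge3$. Then $\ell>0$, and \eqref{eq:scroll} gives $k\le4$. If $k=4$, it also gives $\gamma=0$ and $\kappa+n=2d+9$. So again $D=2d+g+8$, and we are in case (2). It remains to exclude $k\le3$.

If $k=1$, then $n\le g=\gamma<\ell$, against \eqref{eq:scroll}.

If $k=2$, then \eqref{eq:genus} reads $g-1\le d-2s+\ell$. Since $2\ell+9\le n\le g$, we get $d\ge2s+8$. By \eqref{eq:D},
\[
D\le(2d-2\ell)+(4s+2\gamma+1)+(d-2s+\ell)=3d+s+3\le4d-s-5 .
\]

If $k=3$, then \eqref{eq:genus} reads $g-1\le2d-3s+3\gamma-3$. By \eqref{eq:D},
\[
D\le(2d-3\ell)+(4s+2\gamma+1)+(2d-3s+3\gamma-3)=4d-2s-\gamma+4\le4d-2 .
\]
Each of the last two bounds contradicts $D\ge4d-1$.
\end{proof}

\section{Dimension and non-reduced components}\label{sect:dimension}

We now prove Theorem~\ref{thm:main1} and show that it is sharp.

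\begin{proof}[Proof of Theorem~\ref{thm:main1}]
(1) Let $B\subset V(d,g)$ be irreducible. If $H^1(\Nb_\varphi)=0$ for its general member, then $\dim B\le\chi(\Nb_\varphi)\le4d$ by Lemma~\ref{lem:char}. Otherwise Theorem~\ref{thm:main2} gives
\begin{equation}\label{eq:obstructed}
\dim B\le\max\{4d-2,\ 2d+g+8\}.
\end{equation}
This proves the upper bound.

For the equality, let $d\ge5$ and $0\le g\le\pi(d)$. On a smooth quadric, consider the linear system of bidegree $(\lfloor d/2\rfloor,\lceil d/2\rceil)$. It has arithmetic genus $\pi(d)$ and dimension $2d+\pi(d)-1$. For $0\le\delta\le\pi(d)$, its irreducible members with exactly $\delta$ nodes form a non-empty family of codimension $\delta$ (cf.~\cite{Tannenbaum}). Take $\delta=\pi(d)-g$. An integral non-degenerate curve of degree $d\ge5$ lies on at most one quadric. So varying the quadric gives
\[
\dim V(d,g)\ge(2d+g-1)+9 .
\]
The normalization $\varphi$ of such a nodal curve is an immersion. Its deformations, with the source allowed to vary, depend on at least $\chi(N_\varphi)=4d$ parameters (cf.~\cite[\S3.4]{Sernesi}). Small deformations remain birational onto non-degenerate curves and are determined by their images. Hence also $\dim V(d,g)\ge4d$.

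(2), (3) The completed local ring of $H(d,g)$ at $[C]$ is the quotient of a power series ring in $h^0(N_C)$ variables by an ideal with at most $h^1(N_C)$ generators (cf.~\cite[\S3.2]{Sernesi}). Here $h^0(N_C)-h^1(N_C)=4d$. So every component has dimension at least $4d$, and $H(d,g)$ is smooth of dimension $4d$ outside the closed subset
\[
Z=\{[C]\mid H^1(N_C)\ne0\}.
\]

If $g\le2d-9$, then $\dim Z\le4d-1$ by \eqref{eq:obstructed}. Therefore every component is generically smooth of dimension $4d$. The presentation of the local rings now shows that they are complete intersections, hence Cohen-Macaulay. Being generically reduced, $H(d,g)$ is reduced.

If $g\le2d-10$, then $\dim Z\le4d-2$, and $H(d,g)$ is normal by Serre's criterion.
\end{proof}

\begin{cor}\label{cor:BN}
Let $g\ge5$, and let $W$ be a component of $H(d,g)$ whose image in $\mathcal M_g$ has codimension at most $g-5$. Then $H(d,g)$ is generically smooth of dimension $4d$ along $W$.
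\end{cor}

\begin{proof}
Otherwise $H^1(N_C)\neq0$ on all of $W$, and \eqref{eq:obstructed} gives $4d\le\dim W\le2d+g+8$. Hence $2d\le g+8$ and $\dim W\le2g+16$. The group $\mathrm{PGL}(4)$ acts on $W$ with finite stabilizers. So the image of $W$ in $\mathcal M_g$ has dimension at most $2g+1$, that is, codimension at least $g-4$. This is a contradiction.
\end{proof}

\begin{rmk}
Suppose that $g\ge2d-7$. A component of the maximal dimension $2d+g+8$ then has dimension greater than $4d$, so its members have $H^1(N_C)\ne0$. By Theorem~\ref{thm:main2}, its general member lies on a quadric or is a tetragonal curve on a rational ruled surface.
\end{rmk}

The first possibility is classical. We construct the second. Fix integers $s\ge3$ and $m\ge0$. Let $\Sigma$ be the Hirzebruch surface $\mathbb F_0$ if $s$ is even, and $\mathbb F_1$ if $s$ is odd. Let $F$ be a fiber, and let $H$ be the very ample class with $H\cdot F=1$ and $H^2=s$. Then $h^0(H)=s+2$ and $K=-2H+(s-2)F$. Let
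\[
U\subset\PP(H^0(\Sigma,H)^{\oplus4})\times|4H+mF|
\]
be the open set of pairs $(f,C)$ with the following properties:
\begin{itemize}
\item $f:\Sigma\to\PP^3$ is a finite morphism, birational onto its image and ramified at only finitely many points;
\item $C$ is smooth, avoids these points, and is embedded by $f$.
\end{itemize}
A general projection $f$ has the first property, and the pairs of distinct points that it identifies form a family of dimension at most $1$. Since $4H+mF$ is very ample, a general $C$ contains no such pair. Thus $U$ is non-empty.

The curve $f(C)$ is non-degenerate, with
\[
d=4s+m,\qquad g=6s+3m-3=(2d-8)+(m-2s+5).
\]
Let $W_{s,m}$ be the closure of the image of $U$ in $H(d,g)$.

\begin{prop}\label{prop:tetragonal}
We have $\dim W_{s,m}=2d+g+8$, and the general member satisfies $h^1(N_C)=m+1$. Moreover:
\begin{enumerate}
\item If $m\ge2s-5$, then $W_{s,m}$ is a generically non-reduced component of $H(d,g)$, and $h^0(N_C)=\dim W_{s,m}+2s-4$.
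\item If $m=2s-6$, then $H(d,g)$ is not normal.
\end{enumerate}
\end{prop}

\begin{proof}
Taking determinants gives an inclusion $\Nb_f\subset\OO_\Sigma(K+4H)$, which is an equality away from the ramification points. So there is an exact sequence
\[
0\longrightarrow N_{C/\Sigma}\longrightarrow N_C\longrightarrow\OO_C(K+4H)\longrightarrow0 .
\]
Since $-K\cdot C=2d-4s+8>0$, the bundle $N_{C/\Sigma}$ is non-special. By Serre duality on $C$, and because $H^0(\Sigma,-4H)=H^1(\Sigma,-4H)=0$, we obtain
\[
h^1(N_C)=h^0(C,\OO_C(mF))=h^0(\Sigma,mF)=m+1 .
\]
Also $\dim|C|=h^0(N_{C/\Sigma})=2d-4s+g+7$. Hence $\dim U=2d+g+14$.

We claim that each fiber of $U\to H(d,g)$ involves only finitely many surfaces $f(\Sigma)$. If not, there is a one-parameter family of pairs along which $f(\Sigma)$ varies while $f(C)$ is fixed. By Lemma~\ref{lem:char}, its general member has a nonzero characteristic section in $H^0(\Nb_f)$. This section vanishes on $C$ because $f(C)$ is fixed. It therefore gives a nonzero section of $K+4H-C=K-mF$, which is impossible.

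Since $f$ is the normalization of its image, each fiber is a finite union of orbits of $\Aut^0(\Sigma)$. This group has dimension $6$ and acts freely on $U$. Thus $\dim W_{s,m}=2d+g+8$.

If $m\ge2s-5$, then $g\ge2d-8$, and $W_{s,m}$ is a component by Theorem~\ref{thm:main1}(1). At its general point,
\[
h^0(N_C)-\dim W_{s,m}=(4d+m+1)-(4d+m-2s+5)=2s-4>0 .
\]
This proves (1).

If $m=2s-6$, then $g=2d-9$, and $H(d,g)$ has pure dimension $4d$ by Theorem~\ref{thm:main1}(2). The subvariety $W_{s,m}$ has dimension $4d-1$. It consists of singular points, because $h^0(N_C)>4d$. This proves (2).
\end{proof}

The values $m=2s-6$, $2s-5$ and $2s-4$ give the three series listed in the introduction.

Our arguments do not count the components of $H(d,g)$. By Theorem~\ref{thm:main1}(3), distinct components are disjoint when $g\le2d-10$. In that range the following question is therefore one of connectedness.

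\begin{question}
Is $H(d,g)$ irreducible whenever it is non-empty and $g\le2d-9$?
\end{question}

\end{document}
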